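\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Ints{{\mathbf Z}}
\newcommand\one{{\mathbf 1}}
\newcommand\ab{{\mathbf a}}
\newcommand\Ac{{\mathcal A}}
\newcommand\Cc{{\mathcal C}}
\newcommand\Dc{{\mathcal D}}
\newcommand\Fc{{\mathcal F}}
\newcommand\Gc{{\mathcal G}}
\newcommand\Hc{{\mathcal H}}
\newcommand\Ic{{\mathcal I}}
\newcommand\Sc{{\mathcal S}}
\newcommand\Uc{{\mathcal U}}
\newcommand\Vc{{\mathcal V}}
\newcommand\Wc{{\mathcal W}}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\dist{\operatorname{dist}}

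\begin{document}

\title{On spectral measures over a cubulated hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The spectral measure of a self--adjoint matrix over the group algebra of a
cubulated hyperbolic group, of arbitrary dimension, is shown to consist of
finitely many atoms and a density that is bounded except for finitely many
integrable power singularities.
Thus these groups, among them the fundamental groups of closed hyperbolic
$3$--manifolds, admit no singular continuous spectrum and have positive
Novikov--Shubin invariants.
An application is given to sums and products of variables that are free over the
C$^*$--algebra of a quasiconvex subgroup.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Let $\Gamma$ be a countable group and let $\tau$ be the canonical trace on
$M_n(C^*_r(\Gamma))$, normalized by $\tau(1)=n$.
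The {\em spectral measure} of a self--adjoint element $H\in M_n(\Cpx\Gamma)$
is the measure $\mu_H$ on $\Reals$ whose $k$th moment is $\tau(H^k)$.
When $\Gamma=\Gamma_1*_\Lambda\Gamma_2$, elements $x\in M_n(\Cpx\Gamma_1)$ and
$y\in M_n(\Cpx\Gamma_2)$ are free over the Banach algebra $B=M_n(C^*_r(\Lambda))$;
see~\cite{V85}.
The moments of $x+y$ are then governed by Voiculescu's R--transform~\cite{V95}.
Those of $xy$ are governed, if the expectations of $x$ and $y$ are invertible,
by Dykema's formula~\cite{D}
\begin{equation}\label{eq:S}
S_{xy}(b)=S_y(b)S_x(S_y(b)^{-1}bS_y(b)).
\end{equation}
A principal reason for computing these moments is to learn about spectra.
But an identity between germs at $0\in B$ does not reveal whether the measure it
determines has a density, or how large that density can be.

For $B=\Cpx$, Belinschi~\cite{Be} showed that a nontrivial free additive convolution
has no singular continuous part.
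Subordination, as in~\cite{BSTV}, continues the operator--valued transforms
to half--planes.
When $B$ is finite dimensional and the variables come from free groups,
the resulting equations are algebraic, and $\mu_H$ is well understood
\cite{Ao,Sa,SS,ABS}.
In particular, Sauer~\cite{Sa} proved for virtually free groups that
$\mu_{A^*A}((0,\eps])$ is bounded by a positive power of $\eps$, for every
matrix $A$ over the group algebra.
This is the positivity of Novikov--Shubin invariants conjectured by Lott and
L\"uck~\cite{LL}.
Such regularity fails for general groups: there can be infinitely many
atoms~\cite{GZ}, and there need be no power bound~\cite{Gr}.

When $\Lambda$ is infinite, no finite system of equations is available.
Atoms are controlled by results on the Atiyah conjecture~\cite{Li,Sc,J}.
Recently, Bordenave~\cite{Bo} obtained logarithmic moduli of continuity for
operators on certain indicable groups, Nachmias~\cite{Na} excluded eigenvalues for regular
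hyperbolic tilings, and Becker and Oltman~\cite{BO} found absolutely continuous
spectrum for the Anderson model on the hyperbolic square lattice.
We know of no earlier theorem that excludes singular continuous spectrum
for all matrices over the group of a closed hyperbolic $3$--manifold.

Here we treat the hyperbolic groups that can be assembled from the trivial group
by amalgamating over quasiconvex subgroups, in any number of steps.
Call a hyperbolic group {\em cubulated} if a subgroup of finite index acts freely
and cocompactly on a CAT(0) cube complex.
By theorems of Wise~\cite{W21} and Agol~\cite{Ag}, these are exactly the hyperbolic
groups with a quasiconvex virtual hierarchy, and they include all hyperbolic groups
acting properly and cocompactly on such a complex.
Examples are the groups of closed hyperbolic $3$--manifolds~\cite{KM,BW},
finitely presented $C'(1/6)$ groups~\cite{W04}, hyperbolic Coxeter groups~\cite{NR}
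and hyperbolic free--by--cyclic groups~\cite{HW}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a cubulated hyperbolic group and let $H\in M_n(\Cpx\Gamma)$ be
self--adjoint.
Then there are a nonempty finite set $\Sigma\subset\Reals$ and constants
$C<\infty$ and $\beta\in(0,1]$ such that
\begin{equation}\label{eq:main}
\mu_H=\sum_{t\in\Sigma}\mu_H(\{t\})\,\delta_t+f(t)\,dt,
\qquad 0\le f(t)\le C\dist(t,\Sigma)^{\beta-1}.
\end{equation}
The points of $\Sigma$ are algebraic over the field generated by the coefficients
of $H$.
\end{thm}

The proof begins with the commutator estimate that underlies the Putnam--Kato
theorem~\cite{Pu}: normalized states with energy in an interval $I$ send a flux of at most
$|I|/\mu_H(I)$ into any set.
We show that, up to an error of this order, their current is the boundary of an
equivariant $2$--chain of operators whose rank is bounded independently of $I$.
This is a condition on finitely many numbers, and a virial identity shows that it can
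hold only near finitely many energies.

Several ideas are borrowed.
Finite rank operators were used to obtain spectral rigidity for free groups by
Linnell~\cite{Li}.
The way we organize operators according to intersections of subgroups is modelled on the
graded C$^*$--algebras of the $N$--body problem~\cite{ABG}.
The set $\Sigma$ plays the role of the thresholds in the theory of
G\'erard and Nier~\cite{GN} for fibered operators.

In~\S\ref{sec:fin}, we consider subspaces of finite dimension over quasiconvex
subgroups, and show that linear relations among them come from the intersections of the
subgroups.
In~\S\ref{sec:cur}, we apply this to the walls of a cube complex and construct the
$2$--chain.
In~\S\ref{sec:ac}, we derive the virial identity and prove Theorem~\ref{thm:main}.
In~\S\ref{sec:cons}, we draw some consequences and return to free variables.

\section{Finite operators over a quasiconvex subgroup}
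\label{sec:fin}

Let $\Gamma$ be a hyperbolic group.
Put $X=\Gamma\times\{1,\ldots,n\}$ and $\Hc=\ell^2(X)$, with standard basis $(\one_x)$,
and let $\lambda$ be the representation of $\Gamma$ on $\Hc$ by left translation.
Inner products are linear in the first variable, and $\xi\eta^*$ is the operator
$\langle\,\cdot\,,\eta\rangle\xi$.
For a subgroup $\Lambda$, the commutant of $\lambda(\Lambda)$ has the normal
semifinite trace
\[
\Tr_\Lambda(a)=\sum_{x\in\Lambda\backslash X}\langle a\one_x,\one_x\rangle .
\]
All of this applies equally to $\Hc^N$, on replacing $n$ by $nN$.
We will use that an intersection of two quasiconvex subgroups is
quasiconvex~\cite{Sh}.

\begin{lemma}\label{lem:HS}
Let $\Lambda$ and $\Lambda'$ be quasiconvex subgroups.
There is a constant $C$ such that, for all projections $P$ and $P'$ commuting with
$\lambda(\Lambda)$ and $\lambda(\Lambda')$, respectively,
\[
\Tr_{\Lambda\cap\Lambda'}(PP'P)\le C\big(\Tr_\Lambda(P)+\Tr_{\Lambda'}(P')\big).
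\]
\end{lemma}
\begin{proof}
Put $\Lambda''=\Lambda\cap\Lambda'$ and use a left invariant word metric.
The set
\[
A=\{g\in\Gamma\mid\dist(g,\Lambda')\le\dist(g,\Lambda)\}
\]
is $\Lambda''$--invariant.
Let $g\in A$ and let $p\in\Lambda$ and $p'\in\Lambda'$ be nearest points to $g$.
By hyperbolicity and quasiconvexity, a geodesic from $g$ to $1$ contains points $z$
and $z'$ within a fixed distance $c$ of $p$ and $p'$, respectively.
Since $g\in A$, we have $\dist(g,z)\ge\dist(g,z')-2c$.
So $z$ is within $2c$ of the segment from $z'$ to $1$, which stays uniformly close
to $\Lambda'$.
Thus $\dist(p,\Lambda')\le c'$ for a constant $c'$.

The set $L=\{p\in\Lambda\mid\dist(p,\Lambda')\le c'\}$ is a finite union of cosets
$\Lambda''p$.
Indeed, if $p_1,p_2\in\Lambda$ and $p_1b,p_2b\in\Lambda'$ for the same $b$, then
$p_1p_2^{-1}\in\Lambda''$.
If $y$ is a shortest element of the coset $\Lambda y$ and $p\in\Lambda$, then $p$ is a
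nearest point of $\Lambda$ to $py$.
Hence $A\cap\Lambda y\subseteq Ly$.
So every $\Lambda$--orbit contains at most $C_1$ orbits of $\Lambda''$ that lie in $A$,
for a constant $C_1$.
By symmetry, we may assume the same for $\Lambda'$ and the complement of $A$.

Let $\chi$ be the projection onto $\ell^2(A\times\{1,\ldots,n\})$ and let
$\|\cdot\|_2$ be the Hilbert--Schmidt norm for $\Tr_{\Lambda''}$.
As $\langle P\one_x,\one_x\rangle$ is constant on $\Lambda$--orbits, we get
$\|P\chi\|_2^2\le C_1\Tr_\Lambda(P)$.
Likewise $\|(1-\chi)P'\|_2^2\le C_1\Tr_{\Lambda'}(P')$.
Finally, $\|PP'\|_2\le\|P\chi\|_2+\|(1-\chi)P'\|_2$.
\end{proof}

We need estimates that are uniform in a parameter, so we fix an index set $\Ic$
and work with families indexed by it.
Algebraic operations and functional calculus are performed for each $I\in\Ic$
separately, and the index is usually omitted.

\begin{defi}
A {\em $\Lambda$--operator} is a family $a=(a_I)_{I\in\Ic}$ of operators on some $\Hc^N$ that
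commute with $\lambda(\Lambda)$ and satisfy $\|a\|:=\sup_I\|a_I\|<\infty$.
It is {\em $\Lambda$--finite} if $\Tr_\Lambda$ of the range projection of $a_I$
is bounded independently of $I$.
It is {\em $\Lambda$--compact} if it is a norm limit of $\Lambda$--finite operators.
\end{defi}

Range and support projections have equal traces, and the trace of $P\vee P'$ is at most
the sum of the traces of $P$ and $P'$.
So the $\Lambda$--finite operators form a two--sided $*$--ideal in the C$^*$--algebra of
$\Lambda$--operators.
A $\Lambda$--compact projection $F$ is $\Lambda$--finite: if $a$ is $\Lambda$--finite and
$\|F-a\|<1$, then $FaF$ is invertible in the corner determined by $F$.

\begin{lemma}\label{lem:prod}
Let $\Lambda$ and $\Lambda'$ be quasiconvex.
If $a$ is $\Lambda$--compact and $a'$ is $\Lambda'$--compact, then $aa'$ is
$(\Lambda\cap\Lambda')$--compact.
\end{lemma}
\begin{proof}
We may assume $a$ and $a'$ are finite.
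Then $aa'=aPP'a'$, where $P$ is the support projection of $a$ and $P'$ is the
range projection of $a'$.
By Lemma~\ref{lem:HS}, the spectral projection of $PP'P$ for $(\eps^2,1]$ is
$(\Lambda\cap\Lambda')$--finite for every $\eps>0$.
So $PP'$ is within $\eps$ of a $(\Lambda\cap\Lambda')$--finite operator.
\end{proof}

The point of the next proposition is that the operators $Q_u$ are finite, and not
merely compact, while the identity is exact.

\begin{prop}\label{prop:rel}
Let $\Lambda_1,\ldots,\Lambda_r$ be quasiconvex subgroups and let $P_i$ be a
$\Lambda_i$--finite projection on $\Hc$.
For $u\subseteq\{1,\ldots,r\}$, put $\Lambda_u=\bigcap_{i\in u}\Lambda_i$.
There are uniformly bounded families of operators $R$ and $Z_u$, and
$\Lambda_u$--finite projections $Q_u$ on $\Hc$, such that
\begin{equation}\label{eq:rel}
\eta_1=R(\eta_1+\cdots+\eta_r)+\sum_{u\ni1,\ |u|\ge2}Q_uZ_u(\eta_1,\ldots,\eta_r)
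\end{equation}
for all $I\in\Ic$ and all $\eta_i\in P_i\Hc$.
\end{prop}
\begin{proof}
By induction on $|u|$, we construct graded Hilbert spaces $K_u$, depending on $I$.
They are placed in mutually orthogonal blocks of copies of $\Hc$, and operators
are extended by zero, so that everything acts on a single $\Hc^N$.
The space $K_\emptyset$ is $\Hc$, in degree $0$.
For $u\ne\emptyset$, the space $K_u$ lives in finitely many positive degrees, and each of its
homogeneous components is the range of a $\Lambda_u$--finite projection.
Put $K(u)=\bigoplus_{v\subseteq u}K_v$ and let $1_+$ be the projection onto the
orthocomplement of $K_\emptyset$.
We also construct a $\Lambda_u$--finite operator $D_u:K_u\to K(u)$ of degree $-1$ and a
$\Lambda_u$--compact operator $h_u:K(u)\to K(u)$ of degree $+1$.
The sums $D(u)=\sum_{v\subseteq u}D_v$ and $h(u)=\sum_{v\subseteq u}h_v$ are to satisfy
\begin{equation}\label{eq:ind}
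D(u)^2=0,\qquad D(u)h(u)+h(u)D(u)=1\ \text{ in the positive degrees of }K(u).
\end{equation}
We take $D_\emptyset=h_\emptyset=0$.
For $u=\{i\}$, let $K_u$ be a copy of $P_i\Hc$ in degree $1$, let $D_u$ be its
inclusion into $K_\emptyset$ and let $h_u=D_u^*$.

Suppose $|s|\ge2$ and the construction has been made for the proper subsets of $s$.
Let $K$, $D$ and $h$ be the sums of $K_v$, $D_v$ and $h_v$ over $v\subsetneq s$.
Then $D^2=0$, because each $K(v)$ is a subcomplex.
The operator $k=1-Dh-hD$ on $K$ commutes with $D$.
We claim $k1_+$ is $\Lambda_s$--compact.
For $u\subsetneq s$, put
\[
c_u=\sum_{v\cup v'=u}(D_vh_{v'}+h_{v'}D_v)1_+ .
\]
By~\eqref{eq:ind}, $\sum_{v\subseteq u}c_v$ is the projection onto
$\bigoplus_{\emptyset\ne v\subseteq u}K_v$.
By induction on $|u|$, it follows that $c_u$ is the projection onto $K_u$ for $u\ne\emptyset$.
Therefore
\[
k1_+=-\sum_{\substack{v,v'\subsetneq s\\ v\cup v'=s}}(D_vh_{v'}+h_{v'}D_v)1_+,
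\]
and the claim follows from Lemma~\ref{lem:prod}.

The Laplacian $\Delta=DD^*+D^*D$ on $K$ is a $\Lambda_s$--operator that preserves degrees
and commutes with $D$.
Choose $c>0$ with $4\sqrt c\,\|h\|\le1$.
Let $F$ be the spectral projection of $\Delta$ for $[0,c]$ in positive degrees and for
$(0,c]$ in degree $0$.
Then $F$ commutes with $D$, and $\|DF\|\le\sqrt c$.
For $F_+=F1_+$ we obtain
\[
\|F_+-F_+kF_+\|=\|F_+(Dh+hD)F_+\|\le1/2 .
\]
So $F_+kF_+$ is invertible in the corner determined by $F_+$.
Hence $F_+$ is $\Lambda_s$--compact, and thus $\Lambda_s$--finite.
The degree $0$ part of $FK$ is the closure of the image under $D$ of its degree $1$ part.
So $F$ is $\Lambda_s$--finite.

Now attach a cone to the subcomplex $FK$.
Namely, let $K_s$ be a copy of $FK$ with degrees raised by one, let $j:FK\to K_s$ be the
identification, and set
\[
D_s(j\eta)=\eta-jD\eta\qquad(\eta\in FK).
\]
Then $D(s)^2=0$, and $K(s)$ is the direct sum of the subcomplexes $FK\oplus K_s$ and
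$F^\perp K$.
On the first of these, $D(s)j+jD(s)=1$.
For the second, let $g=\Delta^{-1}F^\perp D^*$.
This is a $\Lambda_s$--operator, because $D^*$ takes values in positive degrees,
where $\Delta\ge c$ on $F^\perp K$.
In positive degrees, $Dg+gD=F^\perp$.
Define
\[
h(s)=j+F^\perp hF^\perp+F^\perp kg .
\]
In the positive degrees of $F^\perp K$ we have
\[
Dh(s)+h(s)D=F^\perp(1-k)F^\perp+F^\perp k(Dg+gD)=F^\perp .
\]
So~\eqref{eq:ind} holds for $s$.
The operator $h_s=h(s)-h$ is $\Lambda_s$--compact, since $j$ and $F$ are finite and
$kg=k1_+g$.
This completes the construction.

Finally, let $s=\{1,\ldots,r\}$ and view $\eta=(\eta_1,\ldots,\eta_r)$ as an element
of $\bigoplus_iK_{\{i\}}$.
By~\eqref{eq:ind},
\[
\eta=h(s)(\eta_1+\cdots+\eta_r)+\sum_uD_uh(s)\eta .
\]
Apply the projection $\pi$ onto $K_{\{1\}}=P_1\Hc$.
The operator $\pi D_u$ vanishes unless $1\in u$ and $|u|\ge2$, and in that case it is
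$\Lambda_u$--finite.
Taking $Q_u$ to be its range projection, we get~\eqref{eq:rel}.
\end{proof}

\section{The current of a spectral interval}
\label{sec:cur}

Let $\Gamma$ now be an infinite hyperbolic group acting freely and cocompactly on a
CAT(0) cube complex $Y$.
Then $\Gamma$ is torsion free and acts freely on the cubes, which we orient invariantly.
An edge $e$ runs from $e^-$ to $e^+$, and $[\sigma':\sigma]$ denotes an incidence number.
Cochains are cellular and complex valued, $C_c^*$ denotes those of finite
support, and $\sigma^*$ is the indicator cochain of the cube $\sigma$.
Thus $d\sigma^*=\sum_{\sigma'}[\sigma':\sigma]\,(\sigma')^*$.
An {\em equivariant $q$--chain} with values in a $\Gamma$--module is an equivariant
function $T$ on the $q$--cubes.
Its boundary is
\[
(\partial T)(\sigma)=\sum_{\sigma'}[\sigma':\sigma]\,T(\sigma').
\]

We refer to the hyperplanes of $Y$ as {\em walls}; see~\cite{Sg} for their basic
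properties.
A geodesic edge path crosses each wall at most once.
The stabilizer $\Lambda_W$ of a wall $W$ is quasiconvex and has finitely many orbits
on the edges dual to $W$.
By~\cite{GMRS}, a quasiconvex subgroup $\Lambda$ has finite height: there is a bound on
the number of distinct cosets $g\Lambda$ for which the groups $g\Lambda g^{-1}$
have infinite intersection.
As there are finitely many orbits of walls, there is an integer $m$ such that
\begin{equation}\label{eq:height}
\Lambda_s:=\bigcap_{W\in s}\Lambda_W=\{1\}
\quad\text{for every set $s$ of at least $m$ walls.}
\end{equation}

For a set $\Wc$ of walls, let $q_\Wc:Y\to Y_\Wc$ be the restriction
quotient~\cite[\S2.3]{CS}, which collapses the edges dual to the walls not in $\Wc$.
The space $Y_\Wc$ is a CAT(0) cube complex whose set of walls is $\Wc$.
Each of its cubes is the isomorphic image of a cube of $Y$, and the preimage of a closed cube
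is a convex subcomplex.
Define
\[
\Dc(\Wc)=\bigcup_{\Sc\subseteq\Wc\text{ finite}}q_\Sc^*\,C^*(Y_\Sc),
\qquad
\Cc(\Wc)=\Dc(\Wc)+C_c^*(Y).
\]
These are complexes of bounded cochains on $Y$, and they increase with $\Wc$.
Say $\Wc$ is {\em dense} if every geodesic edge ray in $Y$ crosses a wall in $\Wc$.
A dense set is infinite, since a tail of a ray is again a ray.

\begin{lemma}\label{lem:dense}
There are $m$ pairwise disjoint dense sets of walls.
If $\Wc$ is dense, then the cohomology of $\Cc(\Wc)$ vanishes in positive degrees.
\end{lemma}
\begin{proof}
Fix a vertex $o$.
We choose disjoint finite sets $\Sc_1,\Sc_2,\ldots$ of walls so that every ray starting
within distance $l$ of $o$ crosses a wall in $\Sc_l$.
If $M$ walls have been used before step $l$, it suffices to take all unused walls dual to
an edge in the ball of radius $l+M+1$ about $o$.
The unions of the $\Sc_l$ over the residue classes of $l$ modulo $m$ are dense.

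Let $\Wc$ be dense and write $q=q_\Wc$.
The preimage of a vertex is finite, for otherwise, being convex and locally finite,
it would contain a ray.
So $Y_\Wc$ is locally finite, and the preimage of each closed cube is a finite contractible
complex.
Using these preimages as carriers, one builds cell by cell a proper homotopy inverse of $q$.
Hence $C_c^*(Y)/q^*C_c^*(Y_\Wc)$ is acyclic.

We have $\Dc(\Wc)\cap C_c^*(Y)=q^*C_c^*(Y_\Wc)$.
The inclusion $\subseteq$ holds because all cubes of $Y_\Wc$ lift.
For the reverse inclusion, let $c$ be a cube of $Y_\Wc$ and let $\Sc$ be the finite set of
walls dual to edges meeting $c$.
Each vertex of $c$ is separated from every other vertex of $Y_\Wc$ by a wall in $\Sc$,
so $c^*$ is pulled back from $Y_\Sc$.

Thus $\Cc(\Wc)/\Dc(\Wc)$ is acyclic.
But $\Dc(\Wc)$ is a directed union of copies of the cochain complexes of the
contractible complexes $Y_\Sc$, so it has no cohomology in positive degrees.
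\end{proof}

Fix a self--adjoint $H=\sum_gH_g\,g\in M_n(\Cpx\Gamma)$ and write $\mu=\mu_H$.
We let $H$ act on $\Hc$ by the matrix
\[
H\big((g,i),(g',j)\big)=(H_{g^{-1}g'})_{ij},
\]
which commutes with $\lambda(\Gamma)$.
Let $\Pi_I$ be the spectral projection of $H$ for $I$ and let $X_0=\{1\}\times\{1,\ldots,n\}$.
Then $\mu(I)=\sum_{x\in X_0}\|\Pi_I\one_x\|^2$.
From now on, $\Ic$ is the set of bounded open intervals with $\mu(I)>0$, and
\[
\eps_I=|I|/\mu(I),\qquad \xi_x=\mu(I)^{-1/2}\,\Pi_I\one_x .
\]
For $x=(g,j)$, let $\bar x$ be the vertex $go$.
For the pairs with $H(x,y)\ne0$, choose equivariantly an edge path $\gamma_{xy}$ from
$\bar x$ to $\bar y$.
Let $\gamma_{xy}(e)$ be the signed number of times it traverses $e$.
The {\em current} of $I$ is the equivariant $1$--chain
\begin{equation}\label{eq:J}
J_I(e)=\sum_{x,y}\gamma_{xy}(e)H(x,y)\,\xi_x\xi_y^*,
\end{equation}
where $\Gamma$ acts on operators by conjugation with $\lambda$.
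The sum is finite.
More generally, for a bounded $1$--cochain $\omega$, put
\[
J_I(\omega)=\mu(I)^{-1}\,\Pi_IH_\omega\Pi_I,\qquad
H_\omega(x,y)=H(x,y)\sum_e\gamma_{xy}(e)\,\omega(e),
\]
so that $J_I(e^*)=J_I(e)$.

Let $\Vc$ be the space of all families $(T_I)_{I\in\Ic}$ of bounded operators on $\Hc$,
with no uniform bound assumed, modulo those families with
$\sup_I\|T_I\|/\eps_I<\infty$.
It is a $\Gamma$--module, and $J=(J_I)$ is an equivariant linear map from bounded
$1$--cochains to $\Vc$.
For a nonempty finite set $s$ of walls, let $\Gc_s\subseteq\Vc$ be the subspace of
classes having a representative $T$ with $T=PT$ for some $\Lambda_s$--finite
projection $P$.
Let $\Fc_0$ be the subspace of classes represented by families of uniformly bounded rank.
By~\eqref{eq:height}, $\Gc_s=\Fc_0$ when $|s|\ge m$.

Call a collection $\Uc$ of nonempty finite sets of walls {\em increasing} if it contains
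all finite supersets of its members, and put $\Fc(\Uc)=\sum_{s\in\Uc}\Gc_s$.
For a set $\Wc$ of walls, let
\[
V(\Wc)=\Fc(\{s\mid s\cap\Wc\ne\emptyset\}).
\]
We have $V(\Wc\cup\Wc')=V(\Wc)+V(\Wc')$, and $\Fc_0\subseteq V(\Wc)$ if $\Wc\ne\emptyset$.

\begin{lemma}\label{lem:J}
If $\phi$ is a bounded $0$--cochain, then $J(d\phi)=0$ in $\Vc$.
If $\Wc\ne\emptyset$ and $\omega\in\Cc^1(\Wc)$, then $J(\omega)\in V(\Wc)$.
\end{lemma}
\begin{proof}
Let $\phi$ act on $\Hc$ by multiplication with $\phi(\bar x)$.
Then $H_{d\phi}=[H,\phi]$.
If $t$ is the midpoint of $I$, then
\[
\|\Pi_I[H,\phi]\Pi_I\|=\big\|[\Pi_I(H-t),\Pi_I\phi\Pi_I]\big\|\le|I|\,\|\phi\|_\infty .
\]
This proves the first statement.

An element of $\Cc^1(\Wc)$ is a finite sum of cochains of two kinds: finitely supported
ones, which $J$ sends into $\Fc_0$, and bounded ones $\omega$ supported on the edges dual to a
single wall $W\in\Wc$.
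Let $X_W$ be the set of $x$ such that some path $\gamma_{xy}$ crosses $W$.
It is a finite union of $\Lambda_W$--orbits, so the projection $\chi_W$ onto
$\ell^2(X_W)$ is $\Lambda_W$--finite.
Hence the range projection of the family $(\Pi_I\chi_W)$ is $\Lambda_W$--finite.
Since $H_\omega=\chi_WH_\omega$, we get $J(\omega)\in\Gc_{\{W\}}$.
\end{proof}

\begin{lemma}\label{lem:lattice}
If $\Uc$ and $\Uc'$ are increasing, then $\Fc(\Uc)\cap\Fc(\Uc')=\Fc(\Uc\cap\Uc')$.
\end{lemma}
\begin{proof}
Suppose first that $T_1+\cdots+T_r=0$ in $\Vc$, where $T_i\in\Gc_{s_i}$ and no $s_i$ with
$i\ge2$ is contained in $s_1$.
Choose representatives with $T_i=P_iT_i$, and apply~\eqref{eq:rel} to the vectors
$\eta_i=T_i\zeta$, for $\zeta\in\Hc$.
The term $R(T_1+\cdots+T_r)$ is zero in $\Vc$.
Hence
\begin{equation}\label{eq:push}
T_1\in\sum_{s_1\subsetneq s\subseteq s_1\cup\cdots\cup s_r}\Gc_s .
\end{equation}

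Now let $T=\sum_{s\in\Uc}T_s=\sum_{s\in\Uc'}T'_s$ with $T_s,T'_s\in\Gc_s$.
All sets that occur lie in one finite set $\Sc$ of walls.
We remove from the first sum the terms with $s\notin\Uc'$, in order of increasing $|s|$.
When we reach such an $s$, no other index in either sum is a subset of $s$, because
$\Uc'$ is increasing.
By~\eqref{eq:push}, $T_s$ can be distributed among the spaces $\Gc_{s'}$ with
$s\subsetneq s'\subseteq\Sc$, and these $s'$ belong to $\Uc$.
After finitely many steps we have $T\in\Fc(\Uc\cap\Uc')$.
The other inclusion is clear.
\end{proof}

\begin{lemma}\label{lem:cech}
Let $(\Wc_a)_{a\in A}$ be a finite family of nonempty sets of walls, some $m$ of which are
pairwise disjoint, and let $V_a=V(\Wc_a)$.
Then the sequence
\[
0\to\Fc_0\overset{\delta}{\to}\prod_{a_0}V_{a_0}\overset{\delta}{\to}
\prod_{a_0,a_1}(V_{a_0}+V_{a_1})\overset{\delta}{\to}
\prod_{a_0,a_1,a_2}(V_{a_0}+V_{a_1}+V_{a_2})\overset{\delta}{\to}\cdots
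\]
is exact, where $\delta$ is the \v Cech differential.
\end{lemma}
\begin{proof}
A set meeting every $\Wc_a$ has at least $m$ elements, so Lemma~\ref{lem:lattice} gives
$\bigcap_aV_a=\Fc_0$.
The same lemma shows that $\Uc\mapsto\Fc(\Uc)$ is a lattice homomorphism, so the $V_a$
generate a distributive lattice of subspaces.
Such a family can be split simultaneously~\cite[Ch.~1, Prop.~7.1]{PP}: there is a decomposition
\[
\sum_aV_a=\bigoplus_{\emptyset\ne A'\subseteq A}G_{A'}
\qquad\text{with}\qquad V_a=\bigoplus_{A'\ni a}G_{A'} .
\]
The sequence splits accordingly.
For $A'=A$, the summand is the augmented cochain complex of the simplex on $A$, with
coefficients in $G_A=\Fc_0$.
For $A'\ne A$, it is the complex of $G_{A'}$--valued cochains on this simplex that vanish on the
nonempty face $A\setminus A'$.
All of these are exact.
\end{proof}

\begin{prop}\label{prop:bdry}
There are constants $\rho$ and $C_0$ with the following property.
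For every $I\in\Ic$ there is an equivariant $2$--chain $T_I$, whose values are operators on
$\Hc$ of rank at most $\rho$, such that
\[
\|J_I(e)-(\partial T_I)(e)\|\le C_0\,|I|/\mu(I)\qquad\text{for every edge }e.
\]
\end{prop}
\begin{proof}
Using Lemma~\ref{lem:dense}, choose for each vertex $v$ pairwise disjoint dense sets
$\Wc_{(v,1)},\ldots,\Wc_{(v,m)}$, with $\Wc_{(gv,i)}=g\Wc_{(v,i)}$.
For a cube $\sigma$, let $A(\sigma)$ be the set of pairs $(v,i)$ with $v$ a vertex of $\sigma$.
For $\ab=(a_0,\ldots,a_p)$, put $\Wc_\ab=\Wc_{a_0}\cup\cdots\cup\Wc_{a_p}$, which is dense.

A function of {\em type $(p,q)$} will mean an equivariant function of pairs $(\sigma,\ab)$, where
$\sigma$ is a $q$--cube and $\ab\in A(\sigma)^{p+1}$.
For $p=-1$, this is just an equivariant $q$--chain.
The \v Cech differential $\delta$ in the variable $\ab$ raises $p$.
The boundary $\partial$ in the variable $\sigma$ lowers $q$; it is defined because
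$A(\sigma)\subseteq A(\sigma')$ when $\sigma$ is a face of $\sigma'$.
These operations commute.
Since $\Gamma$ acts freely on cubes, functions can be chosen on orbit representatives
and then extended equivariantly.
They all vanish for $q>\dim Y$.

Put $\theta^{-2}_q=0$ and $\theta^{-1}_q(\sigma)=\sigma^*$.
For $p\ge0$ and $q\ge p+1$, we construct $\theta^p_q$ of type $(p,q)$, with
$\theta^p_q(\sigma,\ab)\in\Cc^{q-p-1}(\Wc_\ab)$, such that
\begin{equation}\label{eq:theta}
d\theta^p_q=\delta\theta^{p-1}_q+(-1)^{p+1}\partial\theta^p_{q+1}.
\end{equation}
This identity holds for $p=-1$.
Proceed by increasing $p$ and, for fixed $p$, by decreasing $q$.
The value of the right hand side at $(\sigma,\ab)$ lies in $\Cc^{q-p}(\Wc_\ab)$.
By the earlier cases of~\eqref{eq:theta}, its coboundary is
\[
(-1)^p\delta\partial\theta^{p-1}_{q+1}+(-1)^{p+1}\partial\delta\theta^{p-1}_{q+1}=0 .
\]
As $q-p\ge1$, Lemma~\ref{lem:dense} provides $\theta^p_q$.

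Let $\Ac^{p,q}$, for $p\ge0$, be the space of functions of type $(p,q)$ whose value at
$(\sigma,\ab)$ lies in $V(\Wc_\ab)$.
Let $\Ac^{-1,q}$ be the space of equivariant $q$--chains with values in $\Fc_0$.
By Lemma~\ref{lem:cech}, the complex $(\Ac^{*,q},\delta)$ is exact for each $q$.
By Lemma~\ref{lem:J}, $\Theta^p=J(\theta^p_{p+2})$ belongs to $\Ac^{p,p+2}$ for $p\ge-1$, and
$\Theta^{-1}$ is the current.
Applying $J$ to~\eqref{eq:theta} with $q=p+1$, and using that $J$ annihilates coboundaries,
we get
\[
\delta\Theta^{p-1}=(-1)^p\partial\Theta^p\qquad(p\ge0).
\]

We now find $\Xi^p\in\Ac^{p,p+3}$, for $p\ge-1$, such that
\begin{equation}\label{eq:Xi}
\Theta^p=\delta\Xi^{p-1}+(-1)^{p+1}\partial\Xi^p\qquad(p\ge0).
\end{equation}
For large $p$ all terms vanish.
If~\eqref{eq:Xi} holds for $p+1$, then
$\delta\Theta^p=(-1)^{p+1}\partial\Theta^{p+1}=(-1)^{p+1}\delta\partial\Xi^p$,
and exactness provides $\Xi^{p-1}$.
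In the end we have $\delta\Theta^{-1}=\partial\Theta^0=\delta\partial\Xi^{-1}$.
Since $\delta$ is injective on $\Ac^{-1,1}$, it follows that $\Theta^{-1}=\partial\Xi^{-1}$.

Choose representatives of bounded rank for the values of $\Xi^{-1}$ on one square from each
orbit, and extend equivariantly.
As there are finitely many orbits of squares and of edges, this gives $T_I$, $\rho$ and $C_0$.
\end{proof}

\section{Absolute continuity of the spectral measure}
\label{sec:ac}

We keep the notation of~\S\ref{sec:cur}.
Proposition~\ref{prop:bdry} gives no bound on $\|T_I\|$, and none will be needed.
Its usefulness lies in the fact that it concerns only finitely many orbits of vectors.
We record their local configuration as follows.

A {\em label} is either a point of $X$ or a pair $(\sigma,i)$, where $\sigma$ is a square and
$1\le i\le2\rho$.
Let $L$ bound the lengths of the paths $\gamma_{xy}$.
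The label $x$ is {\em visible} at the vertices within distance $L$ of $\bar x$, and the label
$(\sigma,i)$ is visible at the vertices of $\sigma$.
Let $N$ bound the number of labels visible at a vertex.

\begin{defi}
A {\em model} consists of vectors $w_a^v\in\Cpx^N$, for $a$ visible at $v$, and unitary
$N\times N$ matrices $U_e$, for the edges $e$, subject to the following conditions:
\begin{enumerate}
\item[(i)] $w_{ga}^{gv}=w_a^v$ and $U_{ge}=U_e$ for all $g\in\Gamma$;
\item[(ii)] $U_ew_a^{e^-}=w_a^{e^+}$ whenever $a$ is visible at both ends of $e$;
\item[(iii)] $\sum_{x\in X_0}\|w_x\|^2=1$, where $w_x$ abbreviates $w_x^{\bar x}$.
\end{enumerate}
Its {\em defects} at $t\in\Reals$ are
\begin{align*}
r_y&=\sum_xH(x,y)\,w_x^{\bar y}-t\,w_y,\\
Z_e&=\sum_{x,y}\gamma_{xy}(e)H(x,y)\,w_x^{e^-}(w_y^{e^-})^*
-\sum_\sigma[\sigma:e]\sum_{i=1}^\rho w_{(\sigma,i)}^{e^-}(w_{(\sigma,\rho+i)}^{e^-})^* .
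\end{align*}
It is a {\em $(t,\eps,\eta)$--model} if $\|Z_e\|\le\eps$ and $\|r_y\|\le\eta$ for all $e$ and $y$.
\end{defi}

By~(i), a model is a point of a fixed finite dimensional real vector space.
Being a $(t,\eps,\eta)$--model is a semialgebraic condition on this point and on
$(t,\eps,\eta)$.
It is defined over the field $\Bbbk$ generated by the real and imaginary parts of the
coefficients of $H$.

\begin{lemma}\label{lem:model}
If $I=(t-\eta,t+\eta)\in\Ic$, then there is a $(t,C_0\eps_I,\eta)$--model.
\end{lemma}
\begin{proof}
Write $T_I(\sigma)=\sum_{i=1}^\rho\xi_{(\sigma,i)}\xi_{(\sigma,\rho+i)}^*$ with equivariantly
chosen vectors in $\Hc$.
Together with the $\xi_x$, this attaches to every label $a$ a vector $\xi_a$, and
$\xi_{ga}=\lambda(g)\xi_a$.
For each vertex $v$, choose a linear isometry $\iota_v$ from the span of the vectors visible
at $v$ into $\Cpx^N$, with $\iota_{gv}=\iota_v\lambda(g)^{-1}$.
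Put $w_a^v=\iota_v\xi_a$.
On the span of the $w_a^{e^-}$ with $a$ visible at both ends of $e$, the map
$\iota_{e^+}\iota_{e^-}^{-1}$ is an isometry.
Extend it to a unitary $U_e$, invariantly in $e$.
Then (i)--(iii) hold.
We have $\|r_y\|=\|(H-t)\xi_y\|\le\eta$, and
$\|Z_e\|=\|J_I(e)-(\partial T_I)(e)\|\le C_0\eps_I$.
\end{proof}

Here is the virial identity.

\begin{lemma}\label{lem:virial}
Suppose a model and a real number $t$ depend differentiably on a real parameter.
Then
\begin{equation}\label{eq:virial}
\dot t=\sum_e\Tr(U_e^*\dot U_eZ_e)
+\sum_{x\in X_0}\big(\langle\dot w_x,r_x\rangle-\langle\dot r_x,w_x\rangle\big),
\end{equation}
where the first sum is over representatives of the orbits of edges.
\end{lemma}
\begin{proof}
Put $\alpha^v(a,b)=\langle\dot w_a^v,w_b^v\rangle$.
If $a$ and $b$ are visible at both ends of $e$, then differentiating~(ii) gives
\[
\Tr\big(U_e^*\dot U_e\,w_a^{e^-}(w_b^{e^-})^*\big)=\alpha^{e^+}(a,b)-\alpha^{e^-}(a,b).
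\]
Substitute this into $\sum_e\Tr(U_e^*\dot U_eZ_e)$.
All summands are $\Gamma$--invariant and the actions are free.
So we may instead sum over representatives of the squares $\sigma$, respectively of the
pairs $(x,y)$, and over all edges.
The terms belonging to a square telescope around its boundary and contribute zero.
The terms belonging to $(x,y)$ telescope along $\gamma_{xy}$.
Thus
\[
\sum_e\Tr(U_e^*\dot U_eZ_e)
=\sum_{(x,y)\in\Gamma\backslash X^2}H(x,y)\big(\alpha^{\bar y}(x,y)-\alpha^{\bar x}(x,y)\big).
\]
For the first part of this sum, take representatives with $y\in X_0$.
Differentiating the definition of $r_y$, we find that it equals
\[
\sum_{y\in X_0}\langle\dot t\,w_y+t\dot w_y+\dot r_y,\,w_y\rangle .
\]
For the second part, take representatives with $x\in X_0$.
Since $\overline{H(x,y)}=H(y,x)$, it equals
$\sum_{x\in X_0}\langle\dot w_x,\,tw_x+r_x\rangle$.
Subtracting and using~(iii) yields~\eqref{eq:virial}.
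\end{proof}

We use the following facts from real algebraic geometry; see~\cite{BCR}.
Sets defined by first order formulas from semialgebraic sets over $\Bbbk$ are semialgebraic
over $\Bbbk$.
A semialgebraic subset of $\Reals$ either contains an interval or is finite, and in the
latter case its points are algebraic over $\Bbbk$.
A semialgebraic family of nonempty sets has a semialgebraic section.
A semialgebraic function of one variable is continuous off a finite set, and has a convergent
Puiseux expansion on each side of each point.

Define the semialgebraic function $\varphi:\Reals\to[0,1]$ by
\[
\varphi(t)=\inf\big(\{1\}\cup\{\eps>0\mid\text{a $(t,\eps,\eta)$--model exists for every }\eta>0\}\big).
\]

\begin{lemma}\label{lem:phi}
For every $t_0\in\Reals$ and each choice of sign, there are $c>0$ and $\kappa\in[0,1)$ such that
$\varphi(t_0\pm s)\sim cs^\kappa$ as $s\downarrow0$.
\end{lemma}
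\begin{proof}
If not, then the Puiseux expansion shows that $\varphi(t_0\pm s)<Ms$ for some $M$ and all
small $s>0$.
For these $s$ there is a $(t_0\pm s,Ms,s^2)$--model, and we may choose it to depend
semialgebraically on $s$.
The entries of $U_e$ and $w_x$ are bounded, so their Puiseux expansions have no negative
powers, and their derivatives are $o(1/s)$.
Similarly, $r_x=O(s^2)$ implies $\dot r_x=O(s)$.
Since $Z_e=O(s)$, the right hand side of~\eqref{eq:virial} tends to $0$ as $s\downarrow0$.
But the left hand side is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Gamma$ is finite, then $H$ is a finite matrix and the result is clear.
If $\Gamma_0$ has finite index in $\Gamma$, then $X$ is a free $\Gamma_0$--set with finitely many
orbits.
So $H$ is also a matrix over $\Cpx\Gamma_0$ with the same coefficients, and its spectral measure
as such is $[\Gamma:\Gamma_0]\,\mu_H$.
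We may therefore assume that we are in the situation of~\S\ref{sec:cur}.

Let $\Sigma$ consist of $0$ together with the zeros and the discontinuities of $\varphi$.
By Lemma~\ref{lem:phi}, $\varphi$ does not vanish on any interval.
So $\Sigma$ is finite and its points are algebraic over $\Bbbk$.
The set of coefficients of $H$ is closed under conjugation, so $\Bbbk$ is algebraic over the
field they generate.
Off $\Sigma$, the function $\varphi$ is continuous and positive.
Applying Lemma~\ref{lem:phi} at the points of $\Sigma$, we find $c>0$ and $\beta\in(0,1]$
such that
\begin{equation}\label{eq:lower}
\varphi(t)\ge c\,\dist(t,\Sigma)^{1-\beta}\qquad(t\notin\Sigma,\ |t|\le\|H\|).
\end{equation}

Consider the upper derivative
\[
\overline D\mu(t)=\limsup_{\eta\downarrow0}\frac{\mu((t-\eta,t+\eta))}{2\eta}.
\]
If $\overline D\mu(t)>M>0$, then Lemma~\ref{lem:model} provides $(t,C_0/M,\eta)$--models for
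arbitrarily small $\eta$, and hence $\varphi(t)\le C_0/M$.
Thus $\overline D\mu(t)\le C_0/\varphi(t)$ for every $t\notin\Sigma$.
The singular part of $\mu$ is concentrated on the set where $\overline D\mu=\infty$, and so it is
carried by $\Sigma$.
The density of the absolutely continuous part equals $\overline D\mu$ almost everywhere.
Now~\eqref{eq:lower} gives~\eqref{eq:main}.
\end{proof}

\begin{remark}
The exponent $\beta$ must be allowed to depend on $H$.
If $g$ has infinite order and $H=(2-g-g^{-1})^k$, then $\mu_H([0,\eps])$ is of order
$\eps^{1/2k}$.
The proof gives no explicit value for $\beta$.
It also says nothing about hyperbolic groups without walls, such as the infinite ones with
property~(T).
\end{remark}

\section{Consequences for groups and for free variables over a Banach algebra}
\label{sec:cons}

The spectral measure of $H$ does not change when the group is enlarged.
So Theorem~\ref{thm:main} holds for every subgroup of a cubulated hyperbolic group.
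We first note that it gives the positivity conjecture of~\cite{LL} for all of these groups.

\begin{cor}
Let $\Gamma$ be a subgroup of a cubulated hyperbolic group and let $A$ be a rectangular matrix
over $\Cpx\Gamma$.
Then there are $C<\infty$ and $\beta>0$ such that
\[
\mu_{A^*A}((0,\eps])\le C\eps^\beta\qquad(\eps>0).
\]
In particular, every regular covering of a finite CW--complex with deck group $\Gamma$ has
positive Novikov--Shubin invariants.
\end{cor}
\begin{proof}
For small $\eps$, the interval $(0,\eps]$ contains no point of $\Sigma$, and the estimate follows
by integrating~\eqref{eq:main}.
For the remaining $\eps$, enlarge $C$.
The second statement is the case where $A$ is a cellular boundary map.
\end{proof}

\begin{cor}
Let $\Gamma$ be a torsion free cubulated hyperbolic group and let $H\in\Cpx\Gamma$ be
self--adjoint and not a scalar.
Then $H$ has purely absolutely continuous spectrum on $\ell^2(\Gamma)$, and $\mu_H$ has a density
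in $L^p(\Reals)$ for some $p>1$.
This applies to the adjacency operator of every locally finite Cayley graph of the fundamental
group of a closed hyperbolic $3$--manifold.
\end{cor}
\begin{proof}
By~\cite{Ag}, \cite{Sc} and~\cite{J}, $\Gamma$ satisfies the strong Atiyah conjecture over $\Cpx$.
Thus the kernel of $H-t$ has integer von Neumann dimension.
As $H-t\ne0$, this dimension is $0$, so $\mu_H$ has no atoms.
The density in~\eqref{eq:main} has compact support and lies in $L^p$ whenever $p(1-\beta)<1$.
Since $\tau$ is faithful, the spectral projections of $H$ vanish on Lebesgue null sets.
\end{proof}

Finally, we return to the measures encoded by the R-- and S--transforms.

\begin{cor}
Let $\Gamma=\Gamma_1*_\Lambda\Gamma_2$ be hyperbolic, where $\Gamma_1$ and $\Gamma_2$ are cubulated
hyperbolic groups and $\Lambda$ is quasiconvex in $\Gamma$.
Let $x\in M_n(\Cpx\Gamma_1)$ and $y\in M_n(\Cpx\Gamma_2)$ be self--adjoint, so that they are free
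over $B=M_n(C_r^*(\Lambda))$.
Then the distribution of every self--adjoint polynomial in $x$, $y$ and elements of
$M_n(\Cpx\Lambda)$ has the form~\eqref{eq:main}.
If $x=a^*a$ with $a\in M_n(\Cpx\Gamma_1)$, then so does the measure on $\Reals$ whose moments are
$\tau((xy)^k)$.
\end{cor}
\begin{proof}
The class of hyperbolic groups having a quasiconvex virtual hierarchy is, by its definition,
closed under such amalgamations.
So $\Gamma$ is cubulated, by~\cite{W21} and~\cite{Ag}.
Apply Theorem~\ref{thm:main} to the polynomial, and to $aya^*$, whose moments are
$\tau((xy)^k)$.
\end{proof}

When the expectations of $x$ and $y$ are invertible, the last measure is the one that
formula~\eqref{eq:S} determines.
So it has finitely many atoms and no singular continuous part, even though the algebra $B$ in
which that formula lives may be infinite dimensional and noncommutative.

\end{document}
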